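\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{questionstar}{Question}
\newtheorem*{theoremstar}{Theorem}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\shA}{\mathcal{A}}
\newcommand{\shC}{\mathcal{C}}
\newcommand{\shH}{\mathcal{H}}
\newcommand{\shK}{\mathcal{K}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sZ}{\mathscr{Z}}
\newcommand{\HH}{\mathrm{HH}}
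\newcommand{\sHH}{\mathcal{HH}}
\newcommand{\hpd}{\natural}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Gr}{Gr}

\title[Canonical bundle formula for categories]{Centers of linear categories, Hodge theory, and the canonical bundle formula for Calabi--Yau category fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the canonical bundle formula of Kodaira, Kawamata and Ambro from varieties to semiorthogonal components. Let $\shA$ be an indecomposable admissible subcategory, linear over a projective base, whose Serre functor is a shifted twist by a line bundle $\sL$ on the base. First, we show that the center of $\shA$ is a normal variety $Y$. Second, we construct a klt pair $(Y,\Delta)$ with $K_Y+\Delta\sim_\QQ \sL$. Finally, we deduce that Calabi--Yau categories can only be fibred over varieties of klt Calabi--Yau type, and that homological projective duals of rectangular Lefschetz Fano varieties have log Fano centers.
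\end{abstract}

\maketitle

\section{Introduction}

Calabi--Yau categories occur as semiorthogonal components of many Fano varieties \cite{KuzCY}, and homological projective duality (HPD) \cite{Kuz07} arranges them in families. Jiang and Leung \cite{JL}, extending an example of Calabrese and Thomas \cite{CT}, found that the total space of such a family can be an ordinary Calabi--Yau manifold: the derived category of a general intersection of $k$ hypersurfaces of degree $e$ in $\PP^{ke-1}$ is fibred in Calabi--Yau categories over $\PP^{k-1}$. So a manifold of Picard number one, which has no nontrivial fibration, may still have categorical ones. This leads to the following problem.

\begin{questionstar}
Over which varieties can a Calabi--Yau category be fibred? More generally, how is the Serre functor of a family of Calabi--Yau categories related to the canonical class of its base?
\end{questionstar}

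We work in the setting of \cite{Kuz11,JL}. Let $f\colon X\to S$ be a morphism of complex projective varieties with $X$ smooth. We call a nonzero $S$-linear admissible subcategory $\shA\subset D(X)$ a \emph{Calabi--Yau fibration} if its Serre functor is $(-\otimes f^*\sL)[n]$ for a line bundle $\sL$ on $S$. Nothing is assumed about the fibres of $f$ or the singularities of $S$.

For $\shA=D(X)$ the answer is the canonical bundle formula, which begins with Kodaira and was developed by Kawamata \cite{Kaw98}, Fujino--Mori \cite{FM} and Ambro \cite{Amb}: the Stein factorization of $f$ carries a klt pair whose log canonical class is $\sL$. For orders, which have zero-dimensional fibres, there are related results of Stafford--Van den Bergh \cite{SVdB} and Ingalls--Yasuda \cite{IY}. Neither approach applies to a general $\shA$. The first uses log canonical thresholds and birational models of the total space, and the second uses a sheaf of algebras. A subcategory comes with none of these, and in the examples above $K_X$ is anti-ample on the fibres. In this paper we prove the formula for every Calabi--Yau fibration.

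\subsection{The center of a linear category}
We first need a substitute for the Stein factorization. The degree zero Hochschild cohomology of $\shA$ localizes to a coherent sheaf of commutative algebras on $S$. We call its spectrum $\nu\colon Y\to S$ the \emph{center} of $\shA$. For a Calabi--Yau fibration we show that $Y$ is normal (Thm. \ref{thm:normal}). The proof computes the action of a central element on Hochschild homology as a trace on coherent sheaves, and then uses the fact that coherent sheaves extend across closed subsets.

\subsection{Hodge theory and the canonical bundle formula}
The general fibres of $\shA$ define a variation of Hodge structure, as in Perry's work \cite{Per22}. We write $\Var(\shA)$ for the dimension of its period image. For any linear category we identify the top Hochschild homology sheaf, up to torsion, with the lowest Hodge piece of a Hodge module (Thm. \ref{thm:top}). This controls the singular fibres without any description of them, and gives the main result.

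\begin{theoremstar}[Thm. \ref{thm:main}]
Let $\shA$ be an indecomposable Calabi--Yau fibration. Its center $Y$ is a normal projective variety, and its general fibre over $Y$ is a connected Calabi--Yau category of dimension $n-\dim Y$. There is an effective $\QQ$-divisor $\Delta$ such that
$$(Y,\Delta)\ \text{is klt}\qquad\text{and}\qquad K_Y+\Delta\sim_\QQ \nu^*\sL.$$
\end{theoremstar}

As in the commutative case, $\Delta$ comes from a discriminant part and a moduli part. The moduli part is nef and abundant, of Iitaka dimension $\Var(\shA)$. For this step we follow Ambro's strategy \cite{Amb}, with a categorical infinitesimal Torelli theorem in place of the geometric one.

\subsection{Application to Calabi--Yau categories}
When $\sL$ is trivial, $(Y,\Delta)$ is a klt Calabi--Yau pair, and $Y$ is uniruled unless the period map is constant (Cor. \ref{cor:CY}). There is also a consequence in which no linear structure is assumed: an indecomposable Calabi--Yau component of the derived category of any smooth projective variety is supported over a translate of an abelian subvariety of its Albanese variety (Cor. \ref{cor:alb}).

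\subsection{Application to homological projective duality}
An HPD category is usually not the derived category of a variety. For a rectangular Lefschetz decomposition of length $m$ on a variety with canonical bundle $\sO(-m)$, the components of its center are nevertheless klt log Fano varieties. We also determine the log canonical classes for its general linear sections (Cor. \ref{cor:HPD}).

\subsection{Convention and scope}
We work over $\CC$, and $D(X)$ is the bounded derived category of coherent sheaves. Categories carry their natural dg enhancements, and an isomorphism of functors means an isomorphism of kernels. \emph{Indecomposable} means not an orthogonal direct sum. A category is \emph{connected} if $\HH^{<0}=0$ and $\HH^0=\CC$.

The embedding $\shA\subset D(X)$ is essential to the proofs, and we make no claim for abstract dg categories. We do not treat fractional Calabi--Yau fibres, and we do not prove that the moduli part is semiample.

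\section{Preliminaries}

In this section $f\colon X\to S$ is as above, and $\shA\subset D(X)$ is any $S$-linear admissible subcategory. We refer to \cite{Kuz11,Per19} for base change of linear categories.

\subsection{Hochschild sheaves}
For an open $W\subset S$ put $X_W=f^{-1}(W)$. The base change $\shA_W\subset D(X_W)$ is admissible, and $\shA\to\shA_W$ is a localization up to direct summands. The right adjoint projection $D(X)\to\shA\subset D(X)$ is $S$-linear. Its kernel $P\in D(X\times X)$ is therefore set-theoretically supported on $X\times_SX$, and restricts to the kernel $P_W$ of the projection to $\shA_W$.

We have $\HH^j(\shA_W)=\Ext^j(P_W,P_W)$, cf. \cite{Kuz09}. For affine $W$ these are the sections of the coherent sheaf
$$\sHH^j(\shA)=R^j(f\circ \mathrm{pr}_1)_*R\mathcal{H}om(P,P).$$
The projection also induces an $\sO_S$-linear idempotent on
$$\sHH_j(X)=\bigoplus_{p-q=j}R^qf_*\Omega_X^p,$$
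by the Hochschild--Kostant--Rosenberg (HKR) isomorphism. Its image $\sHH_j(\shA)$ is coherent, with sections $\HH_j(\shA_W)$ over affine $W$.

\begin{definition}
Put $\sZ=\sHH^0(\shA)$. The \emph{center} of $\shA$ is the finite $S$-scheme $\nu\colon Y=\Spec_S\sZ\to S$. The \emph{support} of $\shA$ is $\nu(Y)$.
\end{definition}

Thus $\shA_W=0$ exactly when $W$ misses the support. For $\shA=D(X)$ we have $\sZ=f_*\sO_X$.

A smooth dg category $\shC$ has an inverse dualizing bimodule $\shC^!=\RHom_{\shC^e}(\shC,\shC^e)$, and
\begin{equation}\label{eq:dual}
\HH_j(\shC)=\Hom_{\shC^e}(\shC^![j],\shC).
\end{equation}
Under this identification the cap product action of $\HH^*(\shC)$ is composition. If $\shC$ is proper, then $\shC^!$ represents the inverse Serre functor. The same statements hold over a base ring.

\begin{lemma}\label{lem:local}
Suppose the Serre functor of $\shA$ is $(-\otimes f^*\sL)[n]$. A trivialization of $\sL$ on an affine open $W$ gives an isomorphism $\omega\colon\shA_W^![n]\to\shA_W$. Cap product gives $\sZ$-linear isomorphisms
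$$\sL\otimes\sHH^j(\shA)\simeq\sHH_{n-j}(\shA).$$
\end{lemma}

\begin{proof}
A localization of a smooth category is smooth, and its inverse dualizing bimodule is obtained by extension of scalars \cite[Prop. 3.10]{Kel}. Hence $\shA_W^![n]$ represents $-\otimes f^*\sL^{-1}$. A section of $\sL$ maps this functor to the identity, and a trivialization does so isomorphically. Now apply \eqref{eq:dual}.
\end{proof}

\subsection{Relative Hochschild homology}
Let $U=\Spec R\subset S$ be a smooth affine open subset of dimension $s$ over which $f$ is smooth. The module $\HH_j(\shA_U/U)$ is a summand of $\bigoplus_{p-q=j}H^q(X_U,\Omega^p_{X_U/U})$. It is therefore locally free and commutes with base change.

\begin{lemma}\label{lem:filt}
There are $R$-linear maps
\begin{align*}
\varphi&\colon\omega_U\otimes\HH_j(\shA_U/U)\to\HH_{j+s}(\shA_U),\\
\theta&\colon\HH_j(\shA_U/U)\to\Omega^1_U\otimes\HH_{j-2}(\shA_U/U),
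\end{align*}
natural for $U$-linear functors and compatible with the action of $\HH^*(\shA_U/U)$, such that:
\begin{enumerate}
\item If $\HH_{>d}(\shA_U/U)=0$, then $\HH_{>d+s}(\shA_U)=0$ and $\varphi$ is bijective for $j=d$.
\item If $\shA=D(X)$, then $\varphi$ is induced by the inclusions $f^*\omega_U\otimes\Omega^p_{X_U/U}\subset\Omega^{p+s}_{X_U}$, and $\theta$ is the Higgs field of the Gauss--Manin connection.
\end{enumerate}
\end{lemma}

\begin{proof}
The Hochschild complex $C=\HH(\shA_U)$ is a module over the commutative dg algebra $\HH(R)$, and $R\otimes^L_{\HH(R)}C=\HH(\shA_U/U)$. This module structure exists with coefficients in any $R$-linear bimodule, functorially in the bimodule. Hence $\HH^*(\shA_U/U)$ acts by $\HH(R)$-linear maps.

Since $\HH_i(R)=\Omega^i_R$, the complexes $\tau_{\ge i}\HH(R)\otimes^L_{\HH(R)}C$ form a finite filtration of $C$ with factors
$$\Omega^i_R[i]\otimes_R\HH(\shA_U/U),\qquad 0\le i\le s.$$
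Let $\varphi$ be induced by the last step of this filtration, and let $\theta$ be the connecting map between the first two factors. Under the hypothesis of (1), the factors with $i<s$ have homology only in degrees $<d+s$, which proves (1). The HKR map is multiplicative and functorial, so for $D(X)$ the filtration is the one by the ideals $f^*\Omega_U^{\ge i}\wedge\Omega^*_{X_U}$. This gives (2), by \cite{KO}.
\end{proof}

The next statement is essentially in \cite[\S 5]{Per22}. We abbreviate ``polarizable variation of rational Hodge structure'' to VHS.

\begin{lemma}\label{lem:vhs}
For every integer $d$ there is a sub-VHS of weight $d$
$$\VV\subset\bigoplus_{k\equiv d\ (2)}R^kf_*\QQ\big(\tfrac{k-d}{2}\big)\big|_U$$
with $\gr_F^p\VV=\HH_{2p-d}(\shA_U/U)$ and Higgs field $\theta$. It is additive in orthogonal sums and compatible with \'etale base change.
\end{lemma}

\begin{proof}
Over $U$ the projection has a perfect kernel $P'$ on $X_U\times_UX_U$. On the Hochschild homology of a fibre it acts, under HKR, by the correspondence $\mathrm{ch}(P'_u)\cdot\mathrm{pr}_1^*\mathrm{td}(X_u)$, see \cite[Thm. 1.2]{MS}. These correspondences form a flat family of Hodge classes. They define an endomorphism of the displayed direct sum, and we take $\VV$ to be its image.
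\end{proof}

\subsection{Lowest Hodge pieces}\label{sec:saito}
Let $Z$ be a smooth projective variety of dimension $s$, and let $\WW$ be a VHS on a dense open subset $U\subset Z$ with $F^{p+1}=0$. All our variations are of geometric origin, so they contain a lattice and have quasi-unipotent local monodromy. Let $N$ be the Hodge module with strict support $Z$ extending $\WW$. We use the following results of Saito \cite{Sai88,Sai91}.
\begin{enumerate}
\item[(S1)] The complex $\gr^F_{-p-s}\DR(N)$ is a torsion-free sheaf $\sS_Z(\WW)$ in degree zero. It extends $\omega_U\otimes F^p$ and is additive in $\WW$.
\item[(S2)] If $Z\setminus U$ is a simple normal crossing divisor, then $\sS_Z(\WW)$ is $\omega_Z$ tensored with the extension of $F^p$ inside the Deligne lattice with residues in $(-1,0]$.
\item[(S3)] If $g\colon Z'\to Z$ is a morphism of smooth projective varieties, finite \'etale over $U$, then $g_*\sS_{Z'}(\WW')=\sS_Z(g_*\WW')$ for a VHS $\WW'$ on $g^{-1}(U)$.
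\end{enumerate}

\begin{lemma}\label{lem:summand}
Suppose that $S$ is smooth of dimension $s$, and that $f$ is surjective and smooth over $U$. Let $\WW\subset R^kf_*\QQ|_U$ be a sub-VHS with $F^{p+1}=0$. Then $\varphi$ extends to a split injection
$$\sS_S(\WW)\to R^{k-p}f_*\Omega_X^{p+s}.$$
\end{lemma}

\begin{proof}
Let $E$ be the direct image of the constant Hodge module on $X$, and put $i=k+s-\dim X$. By the decomposition theorem \cite{Sai88}, the inclusion $N\subset\shH^i(E)$ lifts to a split injection $N[-i]\to E$. The functor $\gr^F\DR$ commutes with projective direct image, so
$$\gr^F_{-p-s}\DR(E)=Rf_*\Omega_X^{p+s}[\dim X-p-s].$$
Together with (S1), this gives a split injection of the required sheaves.

It remains to identify it over $U$. A complex $E$ of filtered right $D$-modules is the last column of its de Rham complex, which gives a natural map $\gr^FE\to\gr^F\DR(E)$. Over $U$ we have $E=\omega_U\otimes Rf_*\Omega^\bullet_{X_U/U}[\dim X-s]$, and this map is induced by the inclusion in Lem. \ref{lem:filt}(2). For $N$ it is an isomorphism in filtration degree $-p-s$. By naturality and the strictness of $E$, our injection restricts to $\varphi$, up to a sign which we may change.
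\end{proof}

Now assume that $Z\setminus U=\sum D_i$ has simple normal crossings and that $\sF=F^p$ has rank one. Let $\overline{\sF}$ be its extension in the Deligne lattice with residues in $[0,1)$. Let $\alpha_i\in[0,1)\cap\QQ$ be the largest number such that a generator of $\overline{\sF}$ at the generic point of $D_i$ lies in the lattice with residues in $[\alpha_i,\alpha_i+1)$. The \emph{Hodge $\QQ$-divisor} is
$$M(\WW)=c_1(\overline{\sF})+\sum\alpha_iD_i.$$
It is nef, and it commutes with pullback along dominant morphisms of such compactifications. Its top self-intersection is the integral of the top power of the Chern form of the Hodge metric. These facts reduce, by a covering, to the case of unipotent monodromy, for which see \cite{Kaw81,Kol}. By (S2),
\begin{equation}\label{eq:round}
\sS_Z(\WW)=\omega_Z\otimes\overline{\sF}\big(\textstyle\sum\lceil\alpha_i\rceil D_i\big).
\end{equation}

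\section{The center of a Calabi--Yau fibration}

\subsection{Traces}
Let $W\subset S$ be affine, and let $\shK_W\subset D(X_W\times X_W)$ consist of the complexes set-theoretically supported on $X_W\times_WX_W$. This support is proper over both factors, so $\shK_W$ acts on $D(X_W)$. We obtain a pairing
$$\HH_*(\shK_W)\otimes\HH_*(X_W)\to\HH_*(X_W),$$
compatible with shrinking $W$. For $K\in\shK_W$, an element $z\in\Ext^j(K,K)$ is a Hochschild cycle of length zero. We denote its class by $\tr(z)\in\HH_{-j}(\shK_W)$.

Vanishing of traces of negative degree and of nilpotent endomorphisms is used in \cite{Tr} to study the Hochschild cohomology of proper Calabi--Yau categories. We need the following local form.

\begin{lemma}\label{lem:trace}
\begin{enumerate}
\item For $z\in\HH^j(\shA_W)$, the class $\tr(z)$ acts on $\HH_*(\shA_W)$ as cap product with $z$.
\item Let $z\in\Ext^j(K,K)$. If $j<0$, then $\tr(z)=0$. If $j=0$, then $\tr(z)=\sum(-1)^i\tr(\shH^i(z))$, and this vanishes when $z$ is nilpotent.
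\end{enumerate}
\end{lemma}

\begin{proof}
(1) Represent the projection by a dg functor $F$, and $z$ by a closed natural endomorphism of $F$. The shuffle product with the length zero chain $z$ sends $a_0\otimes\dots\otimes a_r$ to
$$zF(a_0)\otimes F(a_1)\otimes\dots\otimes F(a_r).$$
On $\shA_W$, the bimodule $\Hom(F-,F-)$ is a model of the diagonal. Our map is the one induced by the endomorphism $z$ of this coefficient bimodule, which is the cap product.

(2) Consider an arrow $K'\to K$ with cone $K''$, and an endomorphism $z'$ of $K'$ compatible with $z$. A choice of homotopy lifts $(z',z)$ to the dg category of arrows and induces an endomorphism $z''$ of $K''$. Additivity of Hochschild homology for the category of arrows gives $\tr(z)=\tr(z')+\tr(z'')$.

The category $\shK_W$ is closed under truncation. For $j\le0$ we have $\Hom(\tau_{\le i}K,(\tau_{>i}K)[j])=0$, so we may take $K'=\tau_{\le i}K$. Induction reduces us to sheaves. These have no negative self-extensions, and a nilpotent endomorphism of a sheaf vanishes on the factors of the filtration by the kernels of its powers.
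\end{proof}

\subsection{Normality}
For the rest of this section, $\shA$ is a Calabi--Yau fibration with Serre functor $(-\otimes f^*\sL)[n]$.

\begin{lemma}\label{lem:extend}
Let $W'\subset W$ be open subsets of $S$, with $W$ affine and $\sL|_W$ trivial. If $z\in\sZ(W')$ is integral over $\sO(W)$, then $z$ is the restriction of an element of $\sZ(W)$.
\end{lemma}

\begin{proof}
Let $\iota\colon X_{W'}\times X_{W'}\to X_W\times X_W$ be the inclusion. The section $z$ acts on $\iota^*\shH^i(P_W)$. Let $G_i\subset\iota_*\iota^*\shH^i(P_W)$ be the subsheaf generated by the image of $\shH^i(P_W)$ under all powers of $z$. By integrality, finitely many powers suffice. Hence $G_i$ is coherent and belongs to $\shK_W$, and it has an endomorphism $z_i$ extending $\shH^i(z)$. Put
$$\xi=\sum(-1)^i\tr(z_i)\in\HH_0(\shK_W).$$
Let $\omega\in\HH_n(\shA_W)$ be as in Lem. \ref{lem:local}. By that lemma, the projection of $\xi\cdot\omega$ to $\HH_n(\shA_W)$ equals $\tilde z\omega$ for some $\tilde z\in\sZ(W)$. On every affine open subset of $W'$, Lem. \ref{lem:trace} gives $\xi=\tr(z)$, and hence $\tilde z\omega=z\omega$. So $\tilde z$ restricts to $z$.
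\end{proof}

\begin{theorem}\label{thm:normal}
We have $\sHH^{<0}(\shA)=0$, and $Y$ is a disjoint union of normal projective varieties. If $\shA$ is indecomposable, then $Y$ is irreducible.
\end{theorem}

\begin{proof}
By Lem. \ref{lem:trace}, a local section of $\sHH^{<0}(\shA)$, or a nilpotent local section of $\sZ$, annihilates $\omega$. It is then zero by Lem. \ref{lem:local}. So $\sHH^{<0}(\shA)=0$ and $Y$ is reduced. It follows that $\HH^0(\shA)=\Gamma(Y,\sO_Y)$. The connected components of $Y$ therefore correspond to the indecomposable orthogonal summands of $\shA$, and these are again Calabi--Yau fibrations.

Suppose that two irreducible components of $Y$ meet. Choose such a pair $Y_1,Y_2$, with $\dim Y_1\ge\dim Y_2$ and $\dim Y_2$ as large as possible. Let $Z\subset S$ be the image of the set of points lying on more than one component. Then $\dim Z<\dim Y_2$. Let $W$ be a small affine neighbourhood of the image of a point of $Y_1\cap Y_2$. The characteristic function of $Y_1$ is an idempotent of $\sZ(W\setminus Z)$, so it extends to $W$ by Lem. \ref{lem:extend}. Since $\nu$ is finite, $\nu^{-1}(Z)$ contains neither $Y_1$ nor $Y_2$. The extension is therefore $1$ on $Y_1$ and $0$ on $Y_2$, a contradiction.

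We may now assume that $Y$ is integral. Let $Z$ be the image of its non-normal locus. A function on the normalization of $\nu^{-1}(W)$ gives an element of $\sZ(W\setminus Z)$ which is integral over $\sO(W)$. By Lem. \ref{lem:extend} it agrees on a dense open subset with an element of $\sZ(W)$. Hence $Y$ is normal.
\end{proof}

\subsection{Blowing up the base locus}\label{sec:blow}
Assume that $\shA$ is indecomposable, and put $s=\dim Y$, $T=\nu(Y)$ and $\sL_Y=\nu^*\sL$. We reduce to the case $S=T=\PP^s$ by blowing up along a base locus, as in \cite{JL}. If $s=0$, we simply replace $S$ by a point.

For $s>0$, embed $S$ in a projective space, and choose a general linear projection to $\PP^s$. Its base locus misses $T$, and it induces a finite surjection $\rho\colon T\to\PP^s$. The preimage of the base locus in $X$ is smooth by Bertini's theorem. Its blowing up $\widetilde X$ maps to $\PP^s$, and $\shA$ is admissible in $D(\widetilde X)$. The objects of $\shA$ are supported away from the exceptional divisor, where the two pullbacks of $\sO(1)$ agree. Hence $\shA$ is $\PP^s$-linear.

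A localization $\shA_W$ depends only on $W\cap T$. The Hochschild sheaves for the new linear structure are thus the direct images of the old ones under $\rho$. The center is still $Y$, and $\sHH_n(\shA)$ is still the direct image of $\sL_Y$. Moreover, $\sL$ is trivial near each finite fibre of $\rho$, so $\shA_W^![n]\simeq\shA_W$ for all small affine $W\subset\PP^s$. These are the only properties used below.

\subsection{The general fibre}
After this reduction, choose a dense affine open $U=\Spec R\subset\PP^s$ such that $f$ is smooth over $U$, $\omega_U$ is trivial, $\shA_U^![n]\simeq\shA_U$, and $U'=\nu^{-1}(U)$ is \'etale over $U$. Put $d=n-s$.

\begin{proposition}\label{prop:fibre}
\begin{enumerate}
\item The top degree of $\HH_*(\shA_U/U)$ is $d$, and $\HH_*(\shA_U/U)$ is a free $\HH^*(\shA_U/U)$-module on one generator of degree $d$. Moreover, $\HH^0(\shA_U/U)=\sO(U')$.
\item For $u\in U$ we have $\shA_u=\bigoplus_{y\in\nu^{-1}(u)}\shA_y$, where each $\shA_y$ is a connected Calabi--Yau category of dimension $d$.
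\item The VHS $\VV$ of Lem. \ref{lem:vhs} is $\nu_*\VV'$ for a VHS $\VV'$ on $U'$ with $F^{d+1}=0$ and $F^d$ of rank one. If $v\in T_yU'$ and $\theta(v)$ kills $F^d\VV'_y$, then $\theta(v)=0$ on $\gr_F\VV'_y$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Thm. \ref{thm:normal} and \eqref{eq:dual}, the top degree of $\HH_*(\shA_U)$ is $n$. By Lem. \ref{lem:filt}(1), the top degree of $\HH_*(\shA_U/U)$ is then $d$.

Write $\shA_U$ as the category of perfect modules over a flat dg $R$-algebra $\Lambda$, and put $\Lambda^e_R=\Lambda\otimes_R\Lambda^{\rm op}$. Let $\Lambda_R^!$ be the inverse dualizing bimodule over $R$. Since $\RHom_{R^e}(R,R^e)\simeq R[-s]$, its restriction to $\Lambda^e$ is $\Lambda^![s]$. So there is an isomorphism
\begin{equation}\label{eq:rel}
\Lambda^!_R[d]\simeq\Lambda
\end{equation}
of $\Lambda^e$-modules. We claim that it lifts to $\Lambda^e_R$.

For a $\Lambda_R^e$-module $K$, the module $K\otimes^L_{R^e}R$ has a filtration with factors $K\otimes\Omega_R^i[i]$. By adjunction, the cone of
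$$\RHom_{\Lambda^e_R}(K,\Lambda)\to\RHom_{\Lambda^e}(K,\Lambda)$$
has a filtration with factors $\wedge^iT_U\otimes\RHom_{\Lambda^e_R}(K,\Lambda)[-i]$ for $i\ge1$. For $K=\Lambda_R^![d]$, the source has cohomology $\HH_{d-j}(\shA_U/U)$ in degree $j$, which vanishes for $j<0$. The map is therefore bijective on $H^0$, and the claim follows.

Now \eqref{eq:dual} over $R$ gives the freeness in (1). The same comparison for $K=\Lambda$ gives $\HH^0(\shA_U/U)=\HH^0(\shA_U)=\sO(U')$. Part (2) follows by base change of (1) and \eqref{eq:rel}, splitting $\shA_u$ by the idempotents of $\sO(\nu^{-1}(u))$.

The idempotent of the diagonal in $U'\times_UU'$ defines an orthogonal summand of $\shA_{U'}$, whose fibre at $y$ is $\shA_y$. Let $\VV'$ be its VHS. By additivity $\nu_*\VV'=\VV$, and $F^d\VV'$ is the invertible $\sO(U')$-module $\HH_d(\shA_U/U)$. Finally, $\theta(v)$ commutes with $\HH^*(\shA_y)$ by Lem. \ref{lem:filt}, and $\HH_d(\shA_y)$ generates $\HH_*(\shA_y)$ over this algebra. This proves (3).
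\end{proof}

We let $\Var(\shA)$ be the dimension of the image of the period map of $\VV'$.

\section{The canonical bundle formula}

\subsection{The top Hochschild sheaf}
The following theorem needs no Calabi--Yau condition.

\begin{theorem}\label{thm:top}
Let $S$ be smooth of dimension $s$, and let $\shA\subset D(X)$ be an $S$-linear admissible subcategory. Suppose that $\HH_*(\shA_U/U)$ is nonzero with top degree $d$, and let $\VV$ be as in Lem. \ref{lem:vhs}. Then $\varphi$ extends to a split injection
$$\sS_S(\VV)\to\sHH_{d+s}(\shA)$$
with torsion cokernel.
\end{theorem}

\begin{proof}
Let $\WW_k$ be the projection of $\VV$ to $R^kf_*\QQ(\frac{k-d}2)$. As a quotient of $\VV$, it has $F^{d+1}=0$. By semisimplicity, $\VV$ is a direct summand of $\bigoplus\WW_k$. Applying Lem. \ref{lem:summand} to each $\WW_k$, we obtain maps
$$\sS_S(\VV)\xrightarrow{\ a\ }\sHH_{d+s}(X)\xrightarrow{\ b\ }\sS_S(\VV),\qquad ba=\mathrm{id},\qquad a|_U=\varphi.$$
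Let $\epsilon$ be the idempotent with image $\sHH_{d+s}(\shA)$. By Lem. \ref{lem:filt}, $a|_U$ is an isomorphism onto $\sHH_{d+s}(\shA)|_U$. Hence $b\epsilon a$ is the identity over $U$. It is the identity everywhere, because $\sS_S(\VV)$ is torsion-free. So $\epsilon a$ is the required map.
\end{proof}

Note that the proof compares the semiorthogonal decomposition with the decomposition theorem only over $U$.

\subsection{Discriminant and moduli parts}

\begin{theorem}\label{thm:main}
Let $\shA$ be an indecomposable Calabi--Yau fibration with Serre functor $(-\otimes f^*\sL)[n]$. Its center $Y$ is a normal projective variety, and its general fibre over $Y$ is a connected Calabi--Yau category of dimension $n-\dim Y$. There is a resolution $\pi\colon Y'\to Y$ with
$$\pi^*\sL_Y\sim_\QQ K_{Y'}+B+M,$$
such that the following hold.
\begin{enumerate}
\item $B$ has simple normal crossing support and coefficients $<1$, and $\pi_*B\ge0$.
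\item $M$ is nef, and its Iitaka and numerical dimensions both equal $\Var(\shA)$.
\item There is a $\QQ$-divisor $\Delta\ge\pi_*B$ such that $(Y,\Delta)$ is klt and $K_Y+\Delta\sim_\QQ\sL_Y$.
\end{enumerate}
\end{theorem}

\begin{proof}
The first assertions are Thm. \ref{thm:normal} and Prop. \ref{prop:fibre}. By \S\ref{sec:blow} we may assume that $\nu\colon Y\to S=\PP^s$ is surjective. Choose $\pi$ to be an isomorphism over $U'$, with $Y'\setminus U'=\sum D_i$ a simple normal crossing divisor. Put $\sF=F^d\VV'$ and $M=M(\VV')$, and use the notation of \S\ref{sec:saito}.

\medskip\noindent\emph{Step 1. The discriminant part.}
The sheaf $\sHH_n(\shA)=\nu_*\sL_Y$ is torsion-free. By Thm. \ref{thm:top}, $\varphi$ extends to an isomorphism
\begin{equation}\label{eq:key}
\sS_S(\VV)\simeq\nu_*\sL_Y.
\end{equation}
Over $U$ it is linear over $\HH^0(\shA_U/U)=\sO(U')$, so it identifies $\omega_{U'}\otimes\sF$ with $\sL_Y|_{U'}$. Under this identification
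$$\pi^*\sL_Y=\omega_{Y'}\otimes\overline{\sF}\big(\textstyle\sum c_iD_i\big)$$
for some integers $c_i$. Set $B=\sum(c_i-\alpha_i)D_i$. Then $\pi^*\sL_Y\sim_\QQ K_{Y'}+B+M$, and \eqref{eq:round} reads $\sS_{Y'}(\VV')=\pi^*\sL_Y(\lceil-B\rceil)$. By (S3),
$$\sS_S(\VV)=\nu_*\big(\sL_Y\otimes\pi_*\sO_{Y'}(\lceil-B\rceil)\big).$$
Since $\nu$ is finite, comparison with \eqref{eq:key} gives
$$\pi_*\sO_{Y'}(\lceil-B\rceil)=\sO_Y$$
as subsheaves of the function field. The function $1$ is a section, so $\lceil-B\rceil\ge0$, and all coefficients of $B$ are $<1$. Along a divisor which is not $\pi$-exceptional, the coefficient of $\lceil-B\rceil$ is zero, so that of $B$ is nonnegative. This proves (1).

\medskip\noindent\emph{Step 2. The moduli part.}
Pass to a connected finite \'etale cover $U_1\to U'$ on which the monodromy of $\VV'$ lies in a neat arithmetic group. By \cite[Thm. 1.1]{BBT}, the period map is the composite of a dominant algebraic morphism $g\colon U_1\to Z_0$, with $Z_0$ quasi-projective, and a closed analytic immersion. After shrinking, $Z_0$ is smooth and $g$ is smooth and surjective. Then $\VV'|_{U_1}=g^*\WW$ for a VHS $\WW$ whose period map is an immersion, and $\dim Z_0=\Var(\shA)$.

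By Griffiths' curvature formula, the Chern form of $F^d\WW$ takes on a tangent vector $w$ a value which is a positive multiple of $\|\theta(w)|_{F^d}\|^2$. If this vanishes, lift $w$ to $U_1$ and apply Prop. \ref{prop:fibre}(3). We get $\theta(w)=0$, and hence $w=0$. So the Chern form is positive, and $M(\WW)$ is nef and big on a simple normal crossing compactification $Z$ of $Z_0$.

Choose a simple normal crossing compactification $Y_1$ of $U_1$ with morphisms $h\colon Y_1\to Y'$ and $g\colon Y_1\to Z$. Then $h^*M\sim_\QQ g^*M(\WW)$. The Iitaka and numerical dimensions of a nef divisor are preserved by surjective pullback. This proves (2).

\medskip\noindent\emph{Step 3. The boundary.}
By (2) and \cite[Prop. 2.1]{Kaw85}, there is a birational morphism $\mu\colon Y''\to Y'$ from a smooth projective variety such that $\mu^*M$ is $\QQ$-linearly equivalent to the pullback of a nef and big divisor under a surjective morphism. By Kodaira's lemma there is then a fixed $\QQ$-divisor $E\ge0$ such that $\mu^*M-\varepsilon E$ is semiample for all small rational $\varepsilon>0$.

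Write $K_{Y''}+B''=\mu^*(K_{Y'}+B)$. The pair $(Y'',B'')$ is sub-klt by (1). For small $\varepsilon$, and for a general effective $G\sim_\QQ\mu^*M-\varepsilon E$ with small coefficients, the pair $(Y'',B''+\varepsilon E+G)$ is still sub-klt. Its log canonical class is $\QQ$-linearly equivalent to the pullback of $\sL_Y$. Hence
$$\Delta=(\pi\mu)_*(B''+\varepsilon E+G)$$
satisfies (3).
\end{proof}

\subsection{Applications to Calabi--Yau categories}
The ring $\bigoplus_{r\ge0}H^0(Y,\sL_Y^r)$ plays the role of the canonical ring of $\shA$. We put $\kappa(\shA)=\kappa(Y,\sL_Y)$.

\begin{corollary}
In the situation of Thm. \ref{thm:main}, this ring is finitely generated. If $\kappa(Y')\ge0$, then the Iitaka--Viehweg inequality holds:
$$\kappa(\shA)\ge\max\{\kappa(Y'),\Var(\shA)\}.$$
\end{corollary}

\begin{proof}
The log canonical ring of a projective klt pair is finitely generated \cite{BCHM}, which gives the first claim. Write $B=B_+-B_-$ for the positive and negative parts. Since $B_-$ is $\pi$-exceptional, $\kappa(\shA)=\kappa(K_{Y'}+B_++M)$. All three summands are $\QQ$-effective, and the inequality follows.
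\end{proof}

\begin{corollary}\label{cor:CY}
Let $\shA$ be an indecomposable $S$-linear admissible subcategory whose Serre functor is $[n]$. Then its center carries a klt pair with $K_Y+\Delta\sim_\QQ0$. If $Y$ is not uniruled, then $K_Y\sim_\QQ0$ and $\Var(\shA)=0$.
\end{corollary}

\begin{proof}
The first claim is Thm. \ref{thm:main}. For the second we may assume $\dim Y>0$. The divisor $K_{Y'}$ is pseudo-effective by \cite{BDPP}. Let $C\subset Y$ be a general complete intersection curve, lifted to $Y'$. The numbers $K_{Y'}\cdot C$, $B\cdot C$ and $M\cdot C$ are nonnegative and have sum zero. So they all vanish, and hence $\Delta\cdot C=0$ and $\Delta=0$. Since $M\cdot C=0$, no multiple of $M$ has a moving part. Thus $\Var(\shA)=0$.
\end{proof}

\begin{corollary}\label{cor:alb}
Let $X$ be any smooth projective variety, and let $\shA\subset D(X)$ be an indecomposable admissible subcategory whose Serre functor is a shift. Then the support of $\shA$ in $\Alb(X)$ is a translate of an abelian subvariety.
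\end{corollary}

\begin{proof}
Every admissible subcategory of $D(X)$ is $\Alb(X)$-linear, by a theorem of Pirozhkov \cite{Pir}. The center is finite over $\Alb(X)$, so it is not uniruled. By Cor. \ref{cor:CY}, $\kappa(Y')\le0$, and so $\nu(Y)$ has Kodaira dimension at most zero. Such a subvariety of an abelian variety is a translate of an abelian subvariety \cite[\S 10]{Ueno}.
\end{proof}

\subsection{Applications to HPD}
Let $F\to\PP(V)$ be a smooth projective variety with $\omega_F=\sO(-m)$, where $m<\dim V$, and with a rectangular Lefschetz decomposition
$$D(F)=\langle\shC,\shC(1),\dots,\shC(m-1)\rangle.$$
Let $L\subset V^\vee$ be a general subspace of dimension $\ell$, where $L=V^\vee$ is allowed. The linear section $\shA^\hpd_{\PP(L)}$ of the HPD category is a $\PP(L)$-linear admissible subcategory in the derived category of the smooth universal hyperplane section $\shH_L\subset F\times\PP(L)$. For $\ell\ge2$ it is the category that \cite{JL} identifies with the HPD of the refined blowing up of $F$.

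\begin{corollary}\label{cor:HPD}
Every connected component $Y$ of the center of $\shA^\hpd_{\PP(L)}$ is a normal variety, and carries a klt pair with
$$K_Y+\Delta\sim_\QQ\nu^*\sO_{\PP(L)}(m-\ell).$$
The pair is log Fano if $\ell>m$, is log Calabi--Yau if $\ell=m$, and has ample log canonical class if $\ell<m$. In particular, the components of the center of the HPD category itself are log Fano.
\end{corollary}

\begin{proof}
Apply Kuznetsov's formula \cite[Thm. 3.5]{KuzCY}, in the enhanced form of \cite{KP}, to the divisor $\shH_L\subset F\times\PP(L)$, with the line bundle $\sO(1,1)$ and the block $\shC\boxtimes D(\PP(L))$. For $m\ge2$ it says that the Serre functor of $\shA^\hpd_{\PP(L)}$ is tensoring with
$$\omega_{\shH_L}(m-1,m-1)[\dim\shH_L+2-2m]=\sO(0,m-\ell)[\dim F+\ell-2m].$$
For $m=1$ this is adjunction. Now apply Thm. \ref{thm:main} to each indecomposable summand.
\end{proof}

\subsection{Examples}

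\begin{example}[The fibrations of Jiang--Leung]
Take $F=\PP^{ke-1}$ with the line bundle $\sO(e)$, and $\ell=m=k$. Then $\shA^\hpd_{\PP(L)}$ is the derived category of the Calabi--Yau intersection of $k$ hypersurfaces of degree $e$ \cite{JL}. For $e\ge3$ the general fibre is connected, so $Y=\PP^{k-1}$ by normality, and $\Delta\sim_\QQ\sO(k)$.

For $e=2$ the general fibre is generated by two orthogonal spinor bundles. The center is the double cover of $\PP^{k-1}$ branched along the discriminant, which has degree $2k$. This is the finite cover suggested by the discussion in \cite{JL}. Its canonical class is trivial, so $\Delta=0$, and Thm. \ref{thm:main} says that it has canonical singularities.
\end{example}

\begin{example}[Pfaffian--Grassmannian duality]
For $F=\Gr(2,7)\subset\PP^{20}$ we have $m=7$. The HPD category is a noncommutative resolution of the Pfaffian variety, which has dimension $17$ \cite{Kuz06}. Cor. \ref{cor:HPD} gives $K_Y+\Delta\sim_\QQ\sO(-14)$, in agreement with the canonical class of that variety. Here the conclusion is obtained from the Lefschetz decomposition of $F$ alone.
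\end{example}

\end{document}
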